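# The Topology of Manifolds with Almost Maximal Yamabe Invariant

Claude

*Autonomous unpublished manuscript*

**Contents**

1 Introduction
 1.1 Main Results of the Paper
 1.2 Classical and New Techniques
 1.3 The Scheme of the Proof

2 The Moduli Space of Almost Round Metrics
 2.1 Almost Killing Spinors
 2.2 The Mass Inequality
 2.3 Charts and Differential Inequalities
 2.4 Moving a Bubble
 2.5 The End of the Moduli Space
 2.6 The Continuity Argument

References

## 1 Introduction

The Yamabe invariant $\sigma(M)$ of a closed manifold measures how much scalar curvature the manifold can carry at unit volume. It is positive exactly when $M$ admits a metric with $\mathrm{scal}>0$, and it never exceeds $\sigma(S^n)$.

The positive mass theorem acts at this upper end. Together with Aubin's local test functions, it shows that every conformal class other than the round one has Yamabe constant strictly below $\sigma(S^n)$, [A], [S1], [LP]. This application is one of the motives for proving the positive mass theorem in all dimensions, [Lo], [SY2], [BW].

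The strict inequality is not uniform, since $\sigma(S^1\times S^{n-1})=\sigma(S^n)$, [K], [S2]. So one wants to know which topology is compatible with Yamabe constants close to that of the sphere.

**Classical and New Results** In dimension three, Bray and Neves computed $\sigma(\mathbb{RP}^3)$, and Akutagawa and Neves completed the classification of the manifolds with larger invariant, [BN], [AN]. In dimension four, LeBrun computed $\sigma(\mathbb{CP}^2)$, [Le], [GuL].

In dimensions $n\ge5$, surgery gives lower bounds, [ADH]. To our knowledge, however, no manifold of dimension $n\geq 5$ was known to satisfy $0<\sigma(M)<\sigma(S^n)$. This includes the spherical space forms, whose invariants are expected to be those of their round metrics, [S2].

In this paper we prove that a manifold with a finite spin covering and almost maximal Yamabe invariant bounds a handlebody with handles of index at most $n/2$. This gives such examples in every dimension, and it shows that the Yamabe invariant distinguishes the standard sphere from all exotic spheres.

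### 1.1 Main Results of the Paper

Throughout, $n\ge3$ and

$$\alpha=\frac{n-2}{2},\quad p=\frac{n+2}{n-2},\quad a=\frac{4(n-1)}{n-2},\quad \Lambda=n(n-1),\quad \omega=\mathrm{Vol}(S^n).$$

Note that $\Lambda p=\Lambda+an$.

**Definition 1 (Yamabe Invariant)** *Let $L=-a\Delta+\mathrm{scal}$ be the conformal Laplacian of a closed manifold $(M^n,g)$. We set*

$$Y(M,[g])=\inf_{f\neq0}\frac{\int fLf}{\|f\|_{p+1}^2},\qquad \sigma(M)=\sup_{[g]}Y(M,[g]),\qquad \sigma_n=\sigma(S^n)=\Lambda\omega^{2/n}.$$

**Theorem 1 (Handlebody Theorem)** *For every $n\ge3$ there is an $\varepsilon_n>0$ with the following property. Let $M^n$ be a closed connected manifold which has a finite spin covering and satisfies*

$$\sigma(M)>\sigma_n-\varepsilon_n .$$

*Then $M$ is diffeomorphic to the boundary of a compact smooth $(n+1)$-manifold built from handles of index $\le n/2$.*

**Theorem 2 (Yamabe Gap)** *The following $n$-manifolds satisfy $0<\sigma(M)\le\sigma_n-\varepsilon_n$:*

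- *all spherical space forms other than $S^n$, in particular $\mathbb{RP}^n$;*
- *the products $T^k\times S^{n-k}$ with $n/2<k\le n-2$;*
- *$\mathbb{CP}^{2k+1}$ for $k\ge1$, $\mathbb{HP}^k$ for $k\ge2$, and the Cayley plane.*

**Theorem 3 (Differentiable Sphere Theorem)** *A homotopy sphere of dimension $n\ge5$ with $\sigma>\sigma_n-\varepsilon_n$ is diffeomorphic to $S^n$.*

For instance, all exotic $7$-spheres admit positive scalar curvature, [GL]. Hence they have $0<\sigma<\sigma_7$.

**Remark 1 (Scope)** The constant $\varepsilon_n$ comes from compactness arguments and is not explicit. We do not compute the invariants in Theorem 2, and we do not claim a converse of Theorem 1. The proof uses the spin covering in an essential way. For $n=3$, Theorem 1 is weaker than [AN]. □

### 1.2 Classical and New Techniques

**Classical Approaches** The upper bounds in dimension three come from inverse mean curvature flow and the Gauß–Bonnet theorem on its level sets. The stability theorem of Mazurowski and Yao for $S^3$, [MY], is also three-dimensional. The bounds in dimension four use the conformal invariance of harmonic two-forms. Neither mechanism is available for $n\ge5$.

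The positive mass theorem is now known to be stable, [DS], [WZ]. These results describe a manifold after a small set has been removed. For our question the topology may lie entirely in such sets, and at many different scales.

**A Cobordism of Bubbles** We construct the handlebody as a moduli space. Its points are metrics in the given conformal class which solve the Yamabe equation up to $n+1$ low modes. For the round sphere this space is hyperbolic space $\mathbb H^{n+1}$. In general, its end consists of bubbles concentrating at the points of $M$.

The plan of filling $M$ by a moduli space is Donaldson's, [D]. The reduction to low modes and the analysis of the end are familiar from [St], [BC], [Br]. The index bound $n/2$ is the counterpart of the bound of Schoen and Yau on the limit sets of conformally flat manifolds with $\mathrm{scal}>0$, [SY1].

**Mass as a Laplacian** The main difficulty is to show that the bubbles stay round as they grow. We measure their failure to be round by an eigenvalue $\tau$ of the twistor operator, which serves as a quasi-local mass in the spirit of Witten's proof, [W]. The underlying identities are those of Friedrich, [F], [BFGK]; for earlier uses of almost parallel spinors in pinching problems, see [AS].

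Our key observation is that the Yamabe action is *subharmonic* on the moduli space, with Laplacian at least $c\tau$. When a bubble shrinks by a factor $e^{-T}$ in a suitable direction, its mass drops at most by $e^{-(n-2)T}$. A superharmonic barrier, which controls the influence of the rest of the moduli space, drops by $e^{-(n-1)T}$. So a definite amount of mass produces a test function whose energy is definitely below that of the sphere.

### 1.3 The Scheme of the Proof

**Round Metrics** Let $M$ be closed, connected and spin, with spinor bundle $S$. We use the bundle $\mathcal S=S\oplus S$, with opposite Clifford multiplications on the two summands. Let $N$ be its rank and $D$ its Dirac operator. The involution $\gamma$ exchanging the summands is parallel and anticommutes with Clifford multiplication. The twistor operator is

$$P_X\psi=\nabla_X\psi+\tfrac1nX\cdot D\psi .$$

Let $\tau(g)\ge0$ be the $2N$-th eigenvalue of $P^*P$, counted with multiplicity. It vanishes on the round sphere. We write $r=\mathrm{scal}-\Lambda$.

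**Definition 2 (Round Metrics)** *The metric $g$ is **$\eta$-round** if*

$$Y(M,[g])\ge\sigma_n-\eta,\qquad\|r\|_\infty\le\eta,\qquad|\mathrm{Vol}(g)-\omega|\le\eta,\qquad\tau(g)\le\eta .$$

We shall fix a small $\eta_0=\eta_0(n)$. For an $\eta_0$-round metric, the $n+1$ eigenvalues of $L$ following the lowest one are separated from all others, by Lemma 2.2 below. Let $\mathcal U_g$ be the sum of their eigenspaces.

**The Moduli Space** Fix a metric $g_*$ on $M$ with $Y(M,[g_*])\ge\sigma_n-\varepsilon$. We set

$$\mathcal W=\{g=u^{2/\alpha}g_*\ :\ g\text{ is }\eta\text{-round for some }\eta<\eta_0,\text{ and }r\in\mathcal U_g\},$$

with the topology of uniform convergence of $u$. On $\mathcal W$ we consider the *excess action* and the *height*,

$$h(g)=\frac12\int\mathrm{scal}\,dV_g-\frac{\Lambda}{p+1}\mathrm{Vol}(g)-(n-1)\omega,\qquad b(g)=\int u\,dV_{g_*}.$$

By Hölder's inequality, $b$ is bounded on $\mathcal W$.

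**Proposition 1.1 (Moduli Space)** *If $\varepsilon$ is small, depending only on $n$, then $\mathcal W$ has a component $\mathcal W_*$ with these properties.*

*(i) $\mathcal W_*$ is a smooth $(n+1)$-manifold of $C\varepsilon$-round metrics, where $C=C(n)$. The function $b:\mathcal W_*\to(0,\infty)$ is smooth and proper.*

*(ii) For some $s_1>0$, the set $\{b\le s_1\}\subset\mathcal W$ lies in $\mathcal W_*$. There is a diffeomorphism $(m,b):\{b\le s_1\}\to M\times(0,s_1]$. It can be chosen equivariant under any finite group of isometries of $g_*$ preserving $\mathcal W$.*

*(iii) At each critical point, the Hessian of $b$ has at least $\lceil n/2\rceil+1$ negative eigenvalues.*

We first derive the theorems from this proposition.

**Corollary 1.2 (Theorem 1)** *Theorem 1 holds.*

**Proof** Choose a metric on $M$ with Yamabe constant $>\sigma_n-\varepsilon>0$, and a finite regular spin covering $\tilde M\to M$ with group $\Gamma$. Pass further to the covering associated with $H_1(\tilde M;\mathbb Z/2)$, on which all spin structures of $\tilde M$ become equal. We may thus assume that $\Gamma$ preserves the spin structure, up to orientation, and hence preserves $\tau$.

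A positive Yamabe constant does not decrease under finite coverings. Indeed, for $f$ on the covering let $\bar f^2$ be the sum of $f^2$ over the fibres. Then $\int\bar fL\bar f\le\int fLf$ and $\|\bar f\|_{p+1}\ge\|f\|_{p+1}$.

So Proposition 1.1 applies to $\tilde M$, and $\Gamma$ acts on $\mathcal W_*$ preserving $b$. The action is free. For if a nontrivial subgroup $\Gamma'$ fixed some $g\in\mathcal W_*$, the constant test function would give

$$\sigma_n-\varepsilon\le Y(\tilde M/\Gamma',[g])\le(\Lambda+C\varepsilon)\Big(\frac{\omega+C\varepsilon}{2}\Big)^{2/n},$$

which is false for small $\varepsilon$.

Thus $H=(\mathcal W_*\cap\{b\ge s_1\})/\Gamma$ is a compact manifold with boundary $M$. By (iii), a sufficiently $C^2$-close Morse approximation of $-b$ has only critical points of index $\le n+1-(\lceil n/2\rceil+1)=\lfloor n/2\rfloor$. □

**Corollary 1.3 (Theorems 2 and 3)** *Theorems 2 and 3 hold.*

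**Proof** Let $M=\partial H$ as in Theorem 1. Then $H$ has no cohomology in degrees $>n/2$. Turning the handles upside down shows that $(H,M)$ is $\lceil n/2\rceil$-connected. In particular $\pi_1M\cong\pi_1H$, and cohomology classes of degree $<n/2$ extend from $M$ to $H$.

It follows that all classes of degree $>n/2$ pulled back from $B\pi_1M$ vanish on $M$. This excludes $T^k\times S^{n-k}$ for $k>n/2$. It also excludes the nontrivial space forms, whose fundamental class is nonzero in group homology (mod $2$ for even $n$).

Products of classes of degree $<n/2$ vanish on $M$ once their total degree exceeds $n/2$. This excludes $\mathbb{CP}^{2k+1}$, and $\mathbb{HP}^k$ for $k\ge3$. Finally, $\mathbb{HP}^2$ and the Cayley plane have Euler characteristic $3$ and do not bound. All these manifolds have finite spin coverings and metrics with $\mathrm{scal}>0$, which proves Theorem 2.

If $M$ is a homotopy sphere, then $H$ is simply connected and acyclic. For $n\ge5$ it is a disc, by Smale's theorem [Sm]. □

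The **proof** of Proposition 1.1 occupies the rest of the paper.

- Ch. 2.1 shows that round metrics resemble the sphere in their spectrum and linear analysis.
- Ch. 2.2 proves the eigenvalue inequality expressing positivity of mass.
- Ch. 2.3 constructs charts and computes the Laplacians of $h$ and $b$.
- Ch. 2.4 compares the decay rates of $\tau$ and $b$.
- Ch. 2.5 describes the end, and Ch. 2.6 propagates roundness inwards from it.

## 2 The Moduli Space of Almost Round Metrics

The positive constants $c,C$ depend only on $n$. Until Ch. 2.5, $o(1)$ denotes a quantity tending to zero with $\eta$, uniformly over all $\eta$-round manifolds. We prove such statements by considering arbitrary sequences with $\eta\to0$, passing to subsequences freely and omitting the sequence index. The mean value of a function is written $\mathrm{av}(f)$.

### 2.1 Almost Killing Spinors

A positive lower bound on $Y$ and a bound on $|\mathrm{scal}|$ give a uniform Sobolev inequality. For $\eta_0$-round metrics, De Giorgi–Moser iteration therefore gives the following.

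**(E1)** If $|f|\le A$ and $\Delta f\ge-A$, then $\sup f_+$ tends to zero with $\|f_+\|_2$, at a rate depending only on $n$ and $A$. This uses only the Sobolev inequality and the volume bound.

**(E2)** The operator $G=L^{-1}$ is uniformly bounded on $C^0$, and a fixed power of $G$ is uniformly bounded from $L^2$ to $C^0$. Normalized eigenfunctions and eigenspinors with bounded eigenvalues are uniformly bounded.

We also have a uniform Poincaré inequality.

**(E3)** The first positive eigenvalue $\lambda$ of $-\Delta$ is at least $n-o(1)$.

Indeed, suppose $\lambda\le n$, with normalized eigenfunction $\phi$. Inserting $1+t\phi$ into the Yamabe quotient gives $a\lambda+\Lambda\ge\Lambda p-Ct-C\eta/t^2$.

We use two standard facts about the twistor operator, [BFGK]. The first is

$$P^*P=\frac{n-1}{n}D^2-\frac{\mathrm{scal}}4. \tag{1}$$

The second is conformal covariance. For $\hat g=\Omega^2g$ and $\hat\psi=\Omega^{1/2}\psi$,

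$$\int|\hat P\hat\psi|^2dV_{\hat g}=\int\Omega^{n-1}|P\psi|^2dV_g,\qquad\int|\hat\psi|^2dV_{\hat g}=\int\Omega^{n+1}|\psi|^2dV_g. \tag{2}$$

In particular, $\tau$ changes by a bounded factor under a conformal change with $\Omega$ and $\Omega^{-1}$ bounded.

The spectrum of $D$ is symmetric. Let $\mu_1\le\mu_2\le\dots$ be its positive eigenvalues, with orthogonal eigenspinors $\psi_i$ normalized by $\mathrm{av}|\psi_i|^2=1$. By (1), for $i\le N$ we have $|\mu_i-n/2|\le C\eta$ and $\|P\psi_i\|_2^2\le C\eta$.

We regard $\Psi=(\psi_1,\dots,\psi_N)$ as a bundle map $\mathbb C^N\to\mathcal S$, and define the Hermitian matrix function

$$Z=\Psi^*\gamma\Psi .$$

Using $\nabla^*\nabla\psi_i=(\mu_i^2-\mathrm{scal}/4)\psi_i$ and $\nabla_X\psi_i=P_X\psi_i-\frac{\mu_i}{n}X\cdot\psi_i$, we obtain

$$-\Delta Z_{ij}=\Big(\mu_i^2+\mu_j^2+\frac2n\mu_i\mu_j-\frac{\mathrm{scal}}2\Big)Z_{ij}-2\langle P\psi_i,\gamma P\psi_j\rangle. \tag{3}$$

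**Lemma 2.1 (Limit Sphere)** *For small $\eta_0$ we have $\mu_{N+1}\ge n/2+c$. Along a sequence with $\eta\to0$ there are uniformly bounded smooth maps $z:M\to\mathbb R^{n+1}$ and anticommuting Hermitian involutions $E_0,\dots,E_n$ of $\mathbb C^N$ such that*

$$\Psi^*\Psi\to I,\qquad Z-\sum z_kE_k\to0,\qquad|z|\to1\qquad\text{in }L^2,$$

$$\Delta z_k+nz_k\to0,\qquad\langle dz_k,dz_l\rangle-(\delta_{kl}-z_kz_l)\to0\qquad\text{in }L^1 .$$

*The measures $z_*dV$ converge to the round measure of $S^n$.*

**Proof** The map $\Psi$ is bounded, and $\nabla_X\Psi=-\frac12X\cdot\Psi+o(1)$ in $L^2$. Hence $d(\Psi^*\Psi)\to0$ in $L^2$, and (E3) gives $\Psi^*\Psi\to I$. If $\mu_{N+1}$ tended to $n/2$, the same argument would produce $N+1$ almost orthonormal vectors in a fibre of rank $N$. This proves the gap.

Put $B(X)=\Psi^*\gamma X\cdot\Psi$. Up to errors tending to zero in $L^2$,

$$dZ=-B,\qquad(\nabla_XB)(X')=\langle X,X'\rangle Z .$$

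For an orthonormal frame $X_1,\dots,X_n$, the tensor $Z\otimes Z+\sum B(X_l)\otimes B(X_l)$ therefore has derivative tending to zero in $L^2$. By (E3) it converges to a constant.

Outside a set of measure $o(1)$, the map $\Psi$ is almost unitary. There the matrices $Z,B(X_1),\dots,B(X_n)$ are almost anticommuting involutions. So the constant has the form $\sum E_k\otimes E_k$ for a system as in the statement. Outside a set of measure $o(1)$, the matrices $Z,B(X_l)$ then differ by $o(1)$ from an orthogonal transform of the $E_k$.

Set $z_k=\mathrm{tr}(ZE_k)/N$. The stated limits follow from this description, from $dZ=-B+o(1)$, and from (3). By the chain rule they imply

$$\Delta(\zeta\circ z)-(\Delta_{S^n}\zeta)\circ z\to0\quad\text{in }L^1 \tag{4}$$

for smooth $\zeta$, where functions on $S^n$ are extended smoothly to $\mathbb R^{n+1}$. Thus any limit of $z_*dV$ annihilates all Laplacians on $S^n$. Its mass is $\omega$, so it is the round measure. □

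For a bounded sequence of functions $f$ on $M$ and $\phi\in L^\infty(S^n)$, we write $f\rightsquigarrow\phi$ if the joint distribution of $(z,f)$ converges to that of $(\mathrm{id},\phi)$. We call the sequence *tame* if $|f|+|\Delta f|$ is uniformly bounded. Tame sequences are bounded in $H^1$.

**Lemma 2.2 (Compactness)** *Along a sequence with $\eta\to0$ the following hold.*

*(i) A sequence bounded in $L^\infty$ and $H^1$ has a subsequence with $f\rightsquigarrow\phi$.*

*(ii) If $f$ is tame, $f\rightsquigarrow\phi$ and $\Delta f\rightsquigarrow\vartheta$, then $\Delta_{S^n}\phi=\vartheta$.*

*(iii) If $f$ is tame and $f\rightsquigarrow\phi\le0$, then $\sup f\le o(1)$.*

*(iv) The eigenvalues of $L$ converge, with multiplicities, to those of the sphere. The eigenfunctions subconverge to spherical harmonics.*

**Proof** For (i), we may assume $f\ge1$. The joint distributions subconverge to a measure $\nu_\xi\,d\xi$ on $S^n\times\mathbb R$. The measures $z_*(|\nabla f|^2dV)$ subconverge to a finite measure $\kappa$ on $\mathbb R^{n+1}$. Put $M_j(\xi)=\int t^jd\nu_\xi(t)$.

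Insert $(\zeta\circ z)f$ into the Yamabe quotient and pass to the limit. For every $\delta>0$,

$$\sigma_n\Big(\int_{S^n}|\zeta|^{p+1}M_{p+1}\Big)^{\frac2{p+1}}\le(1+\delta)a\int_{S^n}|\nabla\zeta|^2M_2+C_\delta\int\zeta^2(d\kappa+M_2\,d\xi).$$

Almost every $\xi\in S^n$ is a Lebesgue point of $M_2$ and $M_{p+1}$ and satisfies $\kappa(B_\rho(\xi))=O(\rho^n)$. At such a point, let $\zeta$ be a compactly supported, almost optimal Euclidean Sobolev function, rescaled to size $\rho\to0$. The last term is of relative order $\rho^2$. We obtain $M_{p+1}(\xi)^{2/(p+1)}\le M_2(\xi)$. By the equality case of Hölder's inequality, $\nu_\xi$ is a Dirac mass. This proves (i).

Part (ii) follows from (4), and (iii) from (E1). By (i), (ii) and (E2), orthonormal eigenfunctions with bounded eigenvalues subconverge to orthonormal spherical harmonics. The test functions $\zeta\circ z$ give the matching upper bounds on the eigenvalues. □

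In particular $\mathcal U_g$ is well defined. Let $\Pi$ be the orthogonal projection onto it. Choose a real basis $x_0,\dots,x_n$ with

$$Lx_k=(\Lambda p+a\kappa_k)x_k,\qquad\mathrm{av}(x_kx_l)=\frac{\delta_{kl}}{n+1}.$$

Then $\kappa_k=o(1)$. After rotating $z$ and the $E_k$, we have $x_k\rightsquigarrow\xi_k$, the coordinate functions of $S^n$.

### 2.2 The Mass Inequality

Put $\tau_i=\mathrm{av}|P\psi_i|^2$ and $\bar\tau=\tau_1+\dots+\tau_N$.

**Proposition 2.3 (Mass Inequality)** *For small $\eta_0$, every $g\in\mathcal W$ satisfies*

$$c\tau\le\bar\tau\le C\tau,\qquad\|r\|_\infty\le C\tau,\qquad\sum_{k=0}^n\kappa_k\ge c\tau .$$

**Proof** Write $\tilde Z=\Pi Z=\sum Z_kx_k$, with constant matrices $Z_k$. By Lemma 2.1, $Z_k\to E_k$. The function $\tilde Z$ is tame, and its limit $\sum\xi_kE_k$ has operator norm one. Applying Lemma 2.2(iii) to $\langle\tilde Zv,v\rangle$ for unit vectors $v$ gives

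$$\|\tilde Z\|_{\mathrm{op}}\le1+o(1)\quad\text{everywhere on }M. \tag{5}$$

*The size of $r$.* The spinors $\psi_i$ and $\gamma\psi_j$ are orthogonal eigenspinors of $D^2$. Hence (1) gives

$$\mathrm{av}\langle P\psi_i,P\gamma\psi_j\rangle=-\tfrac14\mathrm{av}(rZ_{ij}).$$

The left side is $O(\bar\tau)$. Since $r\in\mathcal U_g$ and $Z_k\to E_k$, it follows that $\|r\|_\infty\le C\bar\tau$. We also have $\mathrm{av}(r)=o(1)\bar\tau$, because $\mathrm{av}(x_k)\to0$.

*Comparison of $\tau$ and $\bar\tau$.* Let $\mathcal K$ be the span of the $\psi_i$ and $\gamma\psi_i$ with $i\le N$. The largest eigenvalue of the form $\int|P\cdot|^2$ on $\mathcal K$ lies between $\bar\tau/N$ and $2\bar\tau$. On $\mathcal K^\perp$ the form is at least $c$, by Lemma 2.1. The mixed terms are $O(\|r\|_\infty)$, since $D^2$ preserves $\mathcal K$. The minimax principle gives

$$\bar\tau/N-C\bar\tau^2\le\tau\le2\bar\tau.$$

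*The trace.* Since $|\psi_i|^2\to1$ in $L^2$, formula (1) gives

$$\mu_i^2=\frac{n^2}4+\frac n{n-1}\tau_i+o(1)\bar\tau .$$

We substitute this into (3) and use $(L-\Lambda p)/a=-\Delta-n+r/a$. The result is

$$\frac1a(L-\Lambda p)Z_{ij}=\Big[\frac{n+1}{n-1}(\tau_i+\tau_j)+\Big(\frac1a-\frac12\Big)r+o(1)\bar\tau\Big]Z_{ij}-2\langle P\psi_i,\gamma P\psi_j\rangle. \tag{6}$$

Pairing (6) with $x_k$ shows that $\kappa_k=O(\bar\tau)$. Next, multiply (6) by $\tilde Z_{ji}$, sum over $i,j$ and take the mean. The left side becomes

$$\frac N{n+1}\sum\kappa_k+o(1)\bar\tau.$$

On the right, $Z\tilde Z\to I$ in $L^1$. So the first term contributes $\big(2\frac{n+1}{n-1}+o(1)\big)\bar\tau$, and the term with $r$ contributes $o(1)\bar\tau$. By (5), the last term has absolute value at most $(2+o(1))\bar\tau$. Therefore

$$\frac N{n+1}\sum\kappa_k\ge\Big(\frac4{n-1}-o(1)\Big)\bar\tau .\qquad\square$$

From now on $\eta_0$ is fixed.

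### 2.3 Charts and Differential Inequalities

**Lemma 2.4 (Charts)** *There are $\eta_1\in(0,\eta_0)$ and $t_0,\delta_0>0$, depending only on $n$, with the following property. For each $\eta_1$-round $g\in[g_*]$ there is a smooth family of functions $w(t)$, for $t\in\mathbb R^{n+1}$ with $|t|\le t_0$, such that*

$$g_t=w(t)^{2/\alpha}g\in\mathcal W,\qquad\Pi(w(t)-1)=\alpha\,t\cdot x,\qquad\tfrac12\le w(t)\le2 .$$

*The derivatives of $w(t)$ and $Lw(t)$ in $t$, up to order three, are uniformly bounded in $C^0$. We have $\|w(0)-1\|_\infty\le C\|r\|_\infty$, and $w(0)=1$ if $g\in\mathcal W$. Every metric $w^{2/\alpha}g\in\mathcal W$ with $\|w-1\|_\infty\le\delta_0$ is one of the $g_t$ with $|t|<t_0$.*

**Proof** Consider $T_w=G(w^{p-1}\,\cdot\,)$ on $C^0$. Multiplication by $w$ takes eigenfunctions of the conformal Laplacian of $w^{2/\alpha}g$ to eigenfunctions of $T_w$, with reciprocal eigenvalues.

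By (E2) and Lemma 2.2(iv), the resolvent of $T_1$ is uniformly bounded on $C^0$ along a fixed small circle around $1/(\Lambda p)$. The corresponding spectral projection $\Pi_w$ of $T_w$ thus depends analytically on $w$ near $1$, with uniform bounds. The equation defining $\mathcal W$ is

$$Lw-\Lambda w^p=w^{p-1}\phi,\qquad\phi\in\mathrm{im}\,\Pi_w. \tag{7}$$

For $w$ near $1$ this is equivalent to

$$(1-\Pi)(1-\Pi_w)(w-\Lambda T_ww)=0 .$$

At $w=1$ the left side is $O(\|r\|_\infty)$. Its derivative is $(1-\Pi)(1-\Lambda pG)+O(\|r\|_\infty)$, which is uniformly invertible on $\ker\Pi$. The implicit function theorem gives $w(t)$, its uniqueness and its bounds.

In (7) we have $\phi=T_w^{-1}(w-\Lambda T_ww)$, with the inverse taken on $\mathrm{im}\,\Pi_w$. This gives the bounds for $Lw$, and smoothness on $M$ follows by bootstrapping. For $\eta_1$ and $t_0$ small compared with $\eta_0$, the metrics $g_t$ are $\eta$-round for some $\eta<\eta_0$, using (2) for $\tau$. □

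These charts make the $\eta_1$-round part of $\mathcal W$ locally a smooth $(n+1)$-manifold. The coordinate $t$ is an affine function of the conformal factor, so the transition maps are uniformly bounded in $C^2$. On each chart, $\tau$ and $b$ vary by bounded factors.

For a function $F$ on $\mathcal W$, we denote by $\nabla F$, $\nabla^2F$ and $\Delta_{\mathcal W}F$ at $g$ its Euclidean derivatives at $t=0$ *in the chart centred at $g$*. We decrease $\eta_1$ when needed in the next two lemmas.

**Lemma 2.5 (Subharmonicity of the Action)** *Every $g\in\mathcal W$ has $h(g)\ge-C\varepsilon$ and is $C(\varepsilon+\tau+h_+)$-round. If $g$ is $\eta_1$-round, then*

$$|h(g_t)-h(g)|\le C\tau(g),\qquad\Delta_{\mathcal W}h\ge c\tau .$$

**Proof** The function $1-\Lambda G1=Gr$ lies in $\mathcal U_g$, so it is orthogonal to the positive first eigenfunction of $L$. Thus the lowest eigenvalue of $L$ is $\Lambda$. It follows that $\int\mathrm{scal}\ge\Lambda\mathrm{Vol}$ and, by Hölder's inequality, that $Y\le\Lambda\mathrm{Vol}^{2/n}$. Hence

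$$h\ge(n-1)(\mathrm{Vol}-\omega)\ge-C\varepsilon.$$

Together with Proposition 2.3, this proves the first assertion.

As a function of $w$, the action is $\frac12\int wLw-\frac\Lambda{p+1}\int w^{p+1}$ up to a constant. Its first variation at $w=1$ is $\int r\,\dot w$. Applied at each $g_t$, this gives the bound on $h(g_t)-h(g)$.

At $t=0$ we have $\Pi\,\partial_k^2w=0$ and $r\in\mathcal U_g$. Therefore

$$\partial_k^2h=\int\partial_kw\,(L-\Lambda p)\,\partial_kw .$$

Write $\partial_kw=\alpha x_k+v_k$ with $\Pi v_k=0$. In (7) we have $\phi=\Pi_w\phi$, and $\phi=r$ at $t=0$. Differentiating (7) thus shows that $(L-\Lambda p)v_k=O(\|r\|_\infty)$, and then $v_k=O(\|r\|_\infty)$. Consequently

$$\Delta_{\mathcal W}h=\frac{a\alpha^2\mathrm{Vol}}{n+1}\sum\kappa_k+O(\tau^2)\ge c\tau .\qquad\square$$

**The Spherical Model** We identify $\mathbb H^{n+1}$ with $\mathbb R^{n+1}$ by normal coordinates. For $y=t\theta$ with $|\theta|=1$, put

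$$\Omega_y(\xi)=(\cosh t-\sinh t\;\theta\cdot\xi)^{-1}.$$

By Obata's theorem [O], the functions $\Omega_y^\alpha$ are exactly the positive solutions of $Lw=\Lambda w^p$ on $S^n$. We have

$$\sup|\log(\Omega_y/\Omega_{y'})|=d_{\mathbb H}(y,y'),\qquad\Omega_y^\alpha=1+\alpha\,y\cdot\xi+\frac\alpha2\Big(\frac n2(y\cdot\xi)^2-|y|^2\Big)+O(|y|^3).$$

**Lemma 2.6 (The Height Function)** *Put $q=(n-1)/\alpha$. At an $\eta_1$-round $g\in\mathcal W$:*

*(i) $\Delta_{\mathcal W}(b^q)\le-b^q$.*

*(ii) $\nabla^2b$ has at least $\lceil n/2\rceil+1$ eigenvalues $\le-cb$.*

*(iii) The chart contains a segment starting at $g$ on which $b\le b(g)$, and whose endpoint has $b\le(1-c)b(g)$.*

**Proof** Consider a sequence with $\eta\to0$. By (2) and Proposition 2.3, the scalar curvature of $g_t$ tends uniformly to $\Lambda$. Lemma 2.2 then gives $w(t)\rightsquigarrow\Omega^\alpha_{y(t)}$. The condition on $\Pi w(t)$ shows that $y(t)=t+O(|t|^3)$.

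The bounds on the third derivatives allow us to differentiate this limit twice. At $t=0$, the tame functions $\partial_kw$ and $\partial_k\partial_lw$ satisfy

$$\partial_kw\rightsquigarrow\alpha\xi_k,\qquad\partial_k\partial_lw\rightsquigarrow\alpha\Big(\frac n2\xi_k\xi_l-\delta_{kl}\Big).$$

Now $b(g_t)=b(g)\int w(t)\,d\nu$ for the probability measure $\nu=u\,dV_{g_*}/b(g)$. We have no control over $\nu$, but Lemma 2.2(iii) gives bounds at every point of $M$. Hence

$$|\nabla b|\le(\alpha+o(1))b,\qquad\nabla^2b=\alpha b\Big(\frac n2A-I\Big),$$

where $A\ge-o(1)I$ and $\mathrm{tr}A=1+o(1)$. It follows that

$$\frac{\Delta_{\mathcal W}(b^q)}{b^q}\le q\alpha(\alpha-n)+q(q-1)\alpha^2+o(1)=-(n-1)+o(1).$$

This is (i).

At most $\lfloor n/2\rfloor$ eigenvalues of $A$ can exceed $2/n-c$, for small $c$. This is (ii).

For (iii), choose a unit vector $v$ with $\nabla^2b(v,v)\le-cb$ and $\nabla b\cdot v\le0$. Apply Taylor's formula along $v$, noting that the third derivatives of $b$ are $O(b)$. □

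### 2.4 Moving a Bubble

**Lemma 2.7 (Decay Rates)** *There is a constant $C_1=C_1(n)\geq 1$ with the following property. For every $T\ge1$ there is an $\eta(T)>0$ such that each $\eta(T)$-round $g\in\mathcal W$ can be joined in $\mathcal W$ to a metric $g'$ with*

$$b(g')\le C_1e^{-\alpha T}b(g),\qquad\tau(g')\ge C_1^{-1}e^{-(n-2)T}\tau(g),$$

*by a path on which $b\le C_1b(g)$.*

**Proof** Fix $T$ and consider a sequence with $\eta\to0$. The constants $c,C$ below do not depend on $T$.

**1. Metrics at distance $\le T$.** For $|y|\le T$, extend $\Omega_y$ to a continuous function on $\mathbb R^{n+1}$ between two positive constants. Set

$$w_1=\Lambda G\big((\Omega_y^\alpha\circ z)^p\big),\qquad w_2=\Lambda G(w_1^p).$$

Both sequences are tame and converge to $\Omega_y^\alpha$. By Lemma 2.2(iii), $w_2/w_1\to1$ uniformly. The metric $w_2^{2/\alpha}g$ has scalar curvature $\Lambda(w_1/w_2)^p$, and its volume tends to $\omega$. By (2) it is $o(1)$-round.

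Lemma 2.4 now gives an $o(1)$-round metric $g^y=w_y^{2/\alpha}g\in\mathcal W$, with $w_y$ tame and $w_y\rightsquigarrow\Omega_y^\alpha$. We take $g^0=g$. Lemma 2.2(iii) also gives

$$\sup|\log(w_y/w_{y'})|\le\alpha\,d_{\mathbb H}(y,y')+o(1). \tag{8}$$

Choose a subdivision $0=T_0<\dots<T_J=T$ with equal steps, of size comparable to a sufficiently small dimensional constant. By (8), each $g^{T_{j+1}\theta}$ lies in the chart at $g^{T_j\theta}$. This defines a path from $g$ to $g^{T\theta}$.

**2. The height decays in most directions.** The function $(1-\theta\cdot\xi)^{-\alpha}$ is integrable on $S^n$. So the mean of $\Omega_{t\theta}^\alpha(\xi)$ over $\theta$ is at most $Ce^{-\alpha t}$.

Choose a finite set $\Theta=-\Theta$ of directions for which the same bound holds for the mean over $\Theta$, for all $t\le T$ and all $\xi$. By Lemma 2.2(iii), the mean of $w_{T_j\theta}$ over $\Theta$ is at most $Ce^{-\alpha T_j}$ at every point of $M$. Integration against $u\,dV_{g_*}$ gives

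$$\frac1{|\Theta|}\sum_{\theta\in\Theta}b(g^{T_j\theta})\le Ce^{-\alpha T_j}b(g).$$

By Markov's inequality, more than half of the directions satisfy

$$b(g^{T\theta})\le Ce^{-\alpha T}b(g),\qquad\sum_jb(g^{T_j\theta})\le Cb(g).$$

In particular, these inequalities hold for some antipodal pair $\pm\theta$. Write $g_\pm=g^{\pm T\theta}=\Omega_\pm^2g$.

**3. The mass survives in one of the two directions.** Let $\Psi_\pm$ be the eigenspinor maps of $g_\pm$. For $v=(v_+,v_-)\in\mathbb C^{2N}$, consider the spinor

$$\psi_v=\Omega_+^{-1/2}\Psi_+v_++\Omega_-^{-1/2}\Psi_-v_-$$

on $(M,g)$. By (8), $\Omega_\pm\ge(1-o(1))e^{-T}$ everywhere. Thus (2) and Proposition 2.3 give

$$\int|P\psi_v|^2\le Ce^{(n-1)T}\max\{\tau(g_+),\tau(g_-)\}\,|v|^2 .$$

On the other hand, $\Psi_\pm^*\Psi_\pm\to I$, and

$$\Omega_\pm^{-1/2}\rightsquigarrow f_\pm=(\cosh T\mp\sinh T\;\theta\cdot\xi)^{1/2}.$$

The functions $e^{-T/2}f_\pm$ are uniformly linearly independent in $L^2(S^n)$ for $T\ge1$. By the triangle inequality,

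$$\int|\psi_v|^2\ge\int_{S^n}\big(|v_+|f_+-|v_-|f_-\big)^2-o(1)|v|^2\ge ce^T|v|^2 .$$

So the $\psi_v$ form a $2N$-dimensional space, and the minimax principle gives

$$\tau(g)\le Ce^{(n-2)T}\max\{\tau(g_+),\tau(g_-)\}.$$

One of $g_\pm$ is the required metric. □

### 2.5 The End of the Moduli Space

In this section $M$ and $g_*$ are fixed, with $\varepsilon$ small compared with $\eta_1$. Limits are taken along sequences on this fixed manifold.

**Lemma 2.8 (The End)**

*(i) A sequence of $\eta_1$-round metrics in $\mathcal W$ with $b$ bounded away from zero has a subsequence converging in $\mathcal W$.*

*(ii) Along any sequence in $\mathcal W$ with $b\to0$ we have $\tau\to0$ and $h\to0$.*

*(iii) For small $s_1$ there is a diffeomorphism $(m,b):\{b\le s_1\}\to M\times(0,s_1]$, equivariant as in Proposition 1.1(ii).*

**Proof** **1. Compactness or one bubble.** Let $g=u^{2/\alpha}g_*$ run through a sequence in $\mathcal W$. Then $L_{g_*}u=\mathrm{scal}_g\,u^p$, and $u$ is bounded in $H^1(g_*)$.

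If $\sup u$ is bounded, elliptic estimates and the Harnack inequality give a positive uniform limit of a subsequence. Equation (7) passes to the limit, and so does $\eta_1$-roundness. In this case $b$ does not tend to zero.

Otherwise we rescale at a maximum point of $u$. We obtain a limit $U>0$ on $\mathbb R^n$ with $0\leq-a\Delta U\le(\Lambda+\eta_0)U^p$. The Sobolev inequality gives $\int U^{p+1}\ge(1-C\eta_0)\omega$.

Subtract from $u$ a cut-off copy of $U$, scaled back. The remainder $v$ has $\int|v|^{p+1}\le C\eta_0+o(1)$. Testing the equation with $v$ gives $\|v\|^2_{H^1}\le C\|v\|_{p+1}^{p+1}+o(1)$, where the $H^1$-norm is the one defined by $L_{g_*}$. Since $\eta_0$ is small and $Y\ge\sigma_n/2$, it follows that $v\to0$. So all the volume concentrates in one bubble, and $b\to0$. This proves (i).

**2. The bubble is standard.** By the Kelvin transform and the Brezis–Kato argument, $U(y)\le C|y|^{2-n}$ at infinity. Cut off the $2N$ Euclidean twistor spinors $\phi_0+y\cdot\phi_1$ at radius $\rho$. By (2), their twistor energies for the metric $U^{2/\alpha}g_{\rm Eucl}$ are $O(\rho^{2-n})$. Transplanting them to $M$ shows that $\tau\to0$.

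By Proposition 2.3, $r\to0$ uniformly. So $U$ is a standard bubble, $\mathrm{Vol}\to\omega$ and $h\to0$. This proves (ii).

**3. Reference metrics.** For $o\in M$ and small $\delta$, let $U_{o,\delta}$ be a fixed cut-off of $\big(2\delta/(\delta^2+d_o^2)\big)^\alpha$, where $d_o$ is the $g_*$-distance from $o$. With $G_*=L_{g_*}^{-1}$, put

$$u_1=\Lambda G_*(U_{o,\delta}^p),\qquad u_{o,\delta}=\Lambda G_*(u_1^p).$$

The Green's function is comparable to $d^{2-n}$. Hence both functions are comparable to $\delta^\alpha(\delta+d_o)^{2-n}$. They differ from $U_{o,\delta}$ by $o(1)$ in $H^1$ as $\delta\to0$.

In the metric $u_1^{2/\alpha}g_*$, the quotient $u_{o,\delta}/u_1$ is bounded, has bounded Laplacian and tends to $1$ in $L^2$. By (E1) it tends to $1$ uniformly. Thus $u_{o,\delta}^{2/\alpha}g_*$ has $r\to0$ uniformly. It has $\tau\to0$ as in Step 2. By Lemma 2.4, $\mathcal W$ contains metrics with arbitrarily small $b$.

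Conversely, consider a sequence in $\mathcal W$ with $b\to0$. By Step 2 there are parameters $(o,\delta)$ such that $w=u/u_{o,\delta}$ tends to $1$ in the $L^{p+1}$-norm of the reference metric. It solves $Lw=\mathrm{scal}_g\,w^p$ there. Since $w^{p-1}$ is uniformly integrable in $L^{n/2}$, the Brezis–Kato argument bounds $w$. Then (E1) gives

$$u/u_{o,\delta}\to1\quad\text{uniformly.} \tag{9}$$

**4. Centre and height are coordinates.** Embed $M$ equivariantly in a Euclidean space. Let $m(g)$ be the point of $M$ nearest to the barycentre of $dV_g$. For small $b$ this is a smooth function of $g$. We also have

$$b(g)=\int(G_*1)\,\mathrm{scal}_g\,u^p\,dV_{g_*}.$$

By (9) and dominated convergence,

$$d(m(g),o)/\delta\to0,\qquad b(g)=(c_n+o(1))\,(G_*1)(o)\,\delta^\alpha, \tag{10}$$

for a dimensional constant $c_n>0$.

Apply this to the metrics $g_t$ in the chart at $g$. In the rescaled coordinates, the bounded eigenfunctions $x_k$ converge to first spherical harmonics. Therefore $w(t)$ converges to $\Omega_{y(t)}^\alpha$, with $y(t)=t+O(|t|^3)$, as in Lemma 2.6. By (10), the maps

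$$t\longmapsto\big(\delta^{-1}\exp_o^{-1}m(g_t),\ b(g_t)/b(g)\big)$$

converge to the map assigning to $y(t)$ the centre and the $\alpha$-th power of the scale of the corresponding Euclidean bubble. These are coordinates on $\mathbb H^{n+1}$.

The maps are uniformly bounded in $C^2$, by Lemma 2.4 and (9), so they converge in $C^1$. Hence, for small $b$, the map $(m,b)$ is a local diffeomorphism and is injective on a chart ball of fixed size.

If two metrics with small $b$ have the same $(m,b)$, then (9) and (10) show that the quotient of their conformal factors is close to $1$. They lie in one such ball and therefore coincide. Finally, $(m,b)$ is proper by (i) and (ii), and its domain is nonempty by Step 3. So it maps onto the connected space $M\times(0,s_1]$ for small $s_1$. □

### 2.6 The Continuity Argument

For $s>0$, let $\mathcal D_s$ be the component of $\mathcal W\cap\{b<s\}$ containing the end.

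**Proposition 2.9 (Improvement of Roundness)** *There are $\eta_2\in(0,\eta_1]$ and $C_2$, depending only on $n$, with the following property for small $\varepsilon$. If all metrics in $\mathcal D_s$ are $\eta_2$-round, then they are all $C_2\varepsilon$-round.*

**Proof** Put

$$\tau_*=\sup_{\mathcal D_s}\tau,\qquad S=\sup_{\mathcal D_s}h_+,\qquad\beta=(b/s)^q .$$

By Lemma 2.5 it suffices to bound $\tau_*$ and $S$ by $C\varepsilon$.

**1. A barrier.** By Lemmas 2.5 and 2.6,

$$\Delta_{\mathcal W}(S\beta-h)\le-c\tau-S\beta. \tag{11}$$

By Lemma 2.8, the closure of $\mathcal D_s$ is compact apart from the end, where $h$ and $\beta$ tend to zero. On its frontier we have $b=s$, and so $S\beta-h\ge0$. If $S>0$, then (11) excludes an interior minimum. Thus

$$S\beta-h\ge0\quad\text{on }\mathcal D_s. \tag{12}$$

For $S=0$ this is trivially true.

**2. A bound for $S$.** Given $g\in\mathcal D_s$, let $g'\in\mathcal D_s$ be the endpoint of the segment in Lemma 2.6(iii). By Lemma 2.5 and (12),

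$$h(g)\le h(g')+C\tau_*\le(1-c)^qS+C\tau_* .$$

Taking the supremum gives

$$S\le C\tau_*. \tag{13}$$

**3. Mass lowers the action.** Let $g\in\mathcal D_s$ satisfy $b(g)<s/2$ and $\tau(g)>0$. The chart at $g$ lies in $\mathcal D_s$. On this chart, $\tau\ge c\tau(g)$ and $|\Delta_{\mathcal W}|t|^2|\le C$.

By (11), for a small constant $c'>0$ the function $S\beta-h+c'\tau(g)|t|^2$ has negative $\Delta_{\mathcal W}$ throughout the chart. Its minimum is therefore attained on $|t|=t_0$. Using (12) there, we obtain

$$-h(g)\ge c\tau(g)-S\beta(g). \tag{14}$$

**4. Comparison of the rates.** We may assume $\tau_*>0$. Start at a metric in $\mathcal D_s$ with $\tau\ge\tau_*/2$. Applying Lemma 2.6(iii) a bounded number of times, we reach $g\in\mathcal D_s$ with

$$b(g)<\frac{s}{2C_1},\qquad\tau(g)\ge c\tau_* .$$

Let $T\ge1$ and assume $\eta_2\le\eta(T)$. The path of Lemma 2.7 starting at $g$ stays in $\mathcal D_s$. Its endpoint $g'$ satisfies

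$$b(g')<s/2,\qquad\beta(g')\le e^{-(n-1)T},\qquad\tau(g')\ge ce^{-(n-2)T}\tau_* .$$

Lemma 2.5, (13) and (14) now give

$$C\varepsilon\ge-h(g')\ge\big(ce^{-(n-2)T}-Ce^{-(n-1)T}\big)\tau_* .$$

The constants do not depend on $T$. Fix $T=T(n)$ so large that the bracket is positive, and then fix $\eta_2\le\eta(T)$. We obtain $\tau_*\le C\varepsilon$, and (13) gives $S\le C\varepsilon$. □

**Proof of Proposition 1.1** Take $\varepsilon$ so small that $2C_2\varepsilon<\eta_2$. By Lemmas 2.5 and 2.8, all metrics in $\mathcal D_s$ are $\eta_2$-round when $s$ is small. Let $s_0$ be the supremum of such $s$, and suppose that $s_0<\infty$.

By Lemma 2.4, the union of the $\mathcal D_s$ with $s<s_0$ is open and closed in $\mathcal W\cap\{b<s_0\}$. So it equals $\mathcal D_{s_0}$. By Proposition 2.9, its closure $K$ consists of $C_2\varepsilon$-round metrics. By Lemma 2.8, $K$ is compact apart from the end.

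We claim that $K$ is open in $\{b\le s_0\}$. This is clear at points with $b<s_0$ and at regular points of $b$.

At a critical point with $b=s_0$, use Lemma 2.6(ii) to split the coordinates as $(t',t'')$, with $t'\in\mathbb R^2$ and $b$ strictly concave in $t'$ near $0$. For $\delta'\ll\delta\ll1$ we have $b<s_0$ on the connected set

$$\{|t'|=\delta,\ |t''|\le\delta'\}.$$

By concavity, every point with $|t'|<\delta$, $|t''|\le\delta'$ and $b\le s_0$ is joined to this set by a segment in the $t'$-plane along which $b$ strictly decreases. Hence $\{b<s_0\}$ is connected in this neighbourhood and dense in $\{b\le s_0\}$. This proves the claim.

So $K$ has a neighbourhood consisting of $\eta_2$-round metrics, whose frontier is compact and disjoint from $\{b\le s_0\}$. For $s$ slightly larger than $s_0$, the connected set $\mathcal D_s$ lies in this neighbourhood. This contradicts the choice of $s_0$.

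Thus $s_0=\infty$. Since $b$ is bounded, $\mathcal D_s$ is a component $\mathcal W_*$ of $\mathcal W$ for large $s$. It consists of $C_2\varepsilon$-round metrics. Assertion (i) follows from Lemmas 2.4 and 2.8(i), assertion (ii) from Lemma 2.8(iii), and assertion (iii) from Lemma 2.6(ii). □
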